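\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}\newcommand{\bN}{\mathbb N}
\newcommand{\bF}{\mathbb F}\newcommand{\U}{\mathbf U}\newcommand{\bE}{\mathbf E}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}\newcommand{\cZ}{\mathcal Z}\newcommand{\fq}{\mathfrak q}
\newcommand{\one}{\mathbf 1}\newcommand{\pH}{{}^pH}
\newcommand{\Gr}{\on{Gr}}\newcommand{\Rep}{\on{Rep}}\newcommand{\Hom}{\on{Hom}}
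\newcommand{\RHom}{\on{RHom}}\newcommand{\Ext}{\on{Ext}}\newcommand{\Sym}{\on{Sym}}
\newcommand{\Ind}{\on{Ind}}\newcommand{\CT}{\on{CT}}\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\on{GL}}\newcommand{\ad}{\on{ad}}\newcommand{\perf}{\mathrm{perf}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Derived Satake equivalence for real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a derived geometric Satake equivalence for every real reductive group. The spherical perverse sheaves on the real affine Grassmannian, with all local systems allowed, are identified with the representations of a quantum supergroup $\U$ at a fourth root of unity, given by generators and relations. The whole equivariant derived category is identified with the $\U$-equivariant perfect modules over a polynomial algebra, whose generators are read off from the restricted roots and the minimal parabolic subgroup. Through the real-symmetric correspondence this describes the relative Satake category of every symmetric variety with connected isotropy group, including those with roots of type $N$.
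\end{abstract}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Real and relative Satake categories}
Let $G$ be a connected reductive group over $\bR$, and put $\cK=\bR((t))$ and $\cO=\bR[[t]]$. The real affine Grassmannian is $\Gr=G(\cK)/G(\cO)$. The real Satake category is the dg category
\[\cD=D^b(G(\cO)\backslash\Gr)\]
of equivariant constructible complexes with complex coefficients. We write $\cC\subset\cD$ for the perverse sheaves.

When $G(\bR)$ is connected, Chen and Nadler \cite{CN} identified $\cD$ with the Satake category of the loop space of the corresponding symmetric variety. They also related it to sheaves on the moduli stack of $G$-bundles on the real projective line. To describe $\cD$ in dual terms is therefore a basic local problem both for the geometric Langlands program for real groups and for the relative Langlands program \cite{BZSV}. In this paper we give such a description for every $G$.

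\subsection{Reminder on earlier work}
For a complex group viewed as a real group, $\cC$ is described by the geometric Satake equivalence \cite{MV}, and $\cD$ by its derived version \cite{BF}. For general $G$, Nadler \cite{Na} identified a semisimple subcategory of $\cC$ with the representations of a reductive group. Chen, Macerato, Nadler and O'Brien \cite{CMNO} raised the question of a derived equivalence for real groups and answered it for $\GL_n(\mathbb H)$. Lorentzian and octonionic groups were treated in \cite{CO}, and $\mathrm U(p,q)$ in \cite{CDMN}.

In all these cases the stabilizers in $G(\cO)$ are connected. In general, and already for $\GL_n(\bR)$, the orbits carry non-trivial local systems, $\cC$ is not semisimple, and hypercohomology is neither exact nor faithful. The symmetric variety may have roots of type $N$, which are excluded from the conjectures of \cite{BZSV}. The extension algebra governing the part of $\cD$ generated by Hecke operators is known to be formal and commutative \cite{CY,CN}, but these papers do not compute it. Chen and Nadler ask for a description of the whole category \cite[\S1.2.4]{CN}, and they expect $\cC$ to be the category of representations of a quantum supergroup at a root of unity \cite[\S1.2.6]{CN}. For $\on{PGL}_2(\bR)$, Macerato and Taylor found a block equivalent to representations of quantum $\on{SL}_2$ at a fourth root of unity; see \cite[\S1.2.4]{CY}, where further work in this direction is announced.

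\subsection{Geometric Satake for real groups}
Let $A\subset G$ be a maximal split torus, and let $M$ be the maximal compact subgroup of the real points of its centralizer. Put $\Lambda=X_*(A)$, let $\widehat M$ be the character group of $\pi_0(M)$, and put $\Gamma=\Lambda\times\widehat M$. Write $m_\alpha$ for the multiplicity of a restricted root $\alpha$.

In Section \ref{ss:U} we define a $\Gamma$-graded algebra $\U$. Each simple restricted root $\alpha$ contributes a pair of even generators $e,f$. If $m_\alpha$ is odd it also contributes a pair of odd generators, and if $m_\alpha=1$ a second such pair. Each odd pair satisfies the relations of quantum $\mathfrak{sl}_2$ at $q=\sqrt{-1}$, and the two pairs share their divided powers. Let $\Rep(\U)$ be the category of finite-dimensional $\Gamma$-graded modules.

\begin{thm}[see Theorem \ref{abelian} and Section \ref{ss:change}]\label{intro abelian}
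For every $G$, the weight functors lift to an equivalence of abelian categories
\[\cC\simeq\Rep(\U).\]
\end{thm}

Under a mild integrality condition on $\rho$, which holds if the derived group is simply connected, $\cC$ is closed under convolution and $\U$ is a Hopf algebra. The equivalence is then monoidal, and fusion gives a braiding with a triangular $R$-matrix (Proposition \ref{fusion}).

\subsection{Derived Satake for real groups}
The modules on which the odd generators vanish are the representations of a reductive group $\check H$. Consider a graded representation $\fq$ of $\check H$ with the following weights.
\begin{itemize}
\item The zero weight space is the space of generators of $H^*(BM^0)$.
\item If $\alpha/2$ and $2\alpha$ are not roots and $m_\alpha\geq2$, then $\alpha^\vee$ occurs in degree $m_\alpha$.
\item If $\alpha$ and $2\alpha$ are roots, then $(2\alpha)^\vee$ occurs twice, in degrees $m_\alpha/2+1$ and $m_\alpha/2+m_{2\alpha}$.
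\end{itemize}
Regard the polynomial algebra $\Sym(\fq)$ as a dg algebra with zero differential. Let $D^\U_\perf(\Sym(\fq))$ be the dg category of $\U$-equivariant modules generated by the objects $X\otimes\Sym(\fq)$ with $X\in\Rep(\U)$.

\begin{thm}[see Theorem \ref{main}]\label{intro main}
For every $G$ such a representation $\fq$ exists, and there is an equivalence of dg categories
\[D^b(G(\cO)\backslash\Gr)\simeq D^\U_\perf(\Sym(\fq))\]
extending Theorem \ref{intro abelian}.
\end{thm}

\begin{example}
(1) If $G$ is split then $\fq=0$, and $\cD$ is the derived category of $\Rep(\U)$.

(2) For a complex group, $\fq$ is the dual Lie algebra in degree $2$. For $\GL_n(\mathbb H)$ it is $\mathfrak{gl}_n$ in degree $4$. For $\mathrm U(p,q)$ we recover the description in \cite{CDMN}.

(3) For $\on{SO}(p,q)$ with $q-p\geq2$, the Lie algebra of $\check H$ is $\mathfrak{sp}_{2p}$ if $q-p$ is odd and $\mathfrak{so}_{2p+1}$ if it is even. Here $\fq$ is the standard representation in degree $q-p$, plus trivial summands in degrees $4,8,\dots,4\lfloor(q-p-1)/2\rfloor$.

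(4) For $E_{8(-24)}$ the group $\check H$ has type $F_4$. Here $\fq$ is the $26$-dimensional representation in degree $8$, plus trivial summands in degrees $4$ and $12$.
\end{example}

\begin{remark}
Under the integrality condition above, the equivalence is compatible with convolution by perverse sheaves. We do not prove that it is monoidal on the whole derived category.
\end{remark}

\subsection{Derived Satake for symmetric varieties}
Suppose that $G(\bR)$ is connected, and let $X=G_\bC/K$ be the corresponding symmetric variety. By \cite[Theorem 1.1]{CN}, the category of $\mathfrak L^+G_\bC$-equivariant complexes on the loop space $\mathfrak LX$ is equivalent to the real Satake category, compatibly with the perverse $t$-structures. We obtain:

\begin{corollary}
There are equivalences
\[\on{Perv}(\mathfrak LX/\mathfrak L^+G_\bC)\simeq\Rep(\U),\qquad D^b(\mathfrak LX/\mathfrak L^+G_\bC)\simeq D^\U_\perf(\Sym(\fq)).\]
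\end{corollary}

For instance, the relative Satake category of $\on{SL}_n/\on{SO}_n$ is the derived category of $\Rep(\U)$.

\subsection{Outline of the proof}
We use the weight functors in place of hypercohomology. In real rank one we compute $\cC$ by hand. Restriction to Levi subgroups then gives the generators of $\U$ in general. The relations, and Theorem \ref{intro abelian}, follow from the fact that a weight space is represented by the convolution of a very antidominant and a very dominant standard sheaf. This is a geometric form of a construction of Lusztig \cite[Chapter 23]{Lu}.

The difference between $D^b(\cC)$ and $\cD$ is measured by an algebra $\cR$. We compute it one degree at a time, in the block of a Steinberg object, which is semisimple. Supports force each new generator to have a weight comparable with zero. By Weyl symmetry the weight is a multiple of a root, and the generator can be found in rank one. The formality of $\cR$ comes from fusion, through an Eckmann--Hilton argument. For groups which are not quasi-split, we also use the parity vanishing theorem of Chen and Yi (Theorem \ref{CY}).

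\subsection{Organization}
Section \ref{s:sheaves} fixes conventions on sheaves. Section \ref{s:spectral} defines $\U$, $\check H$ and $\fq$. Section \ref{s:constructible} treats weight functors, fusion, standard sheaves and real rank one. Section \ref{s:main} proves the two theorems.

\section{Constructible sheaves on real varieties}\label{s:sheaves}

Sheaves on a real variety live on its real points, with the classical topology. For stacks and ind-schemes we follow \cite[\S2]{CMNO} and \cite[\S2.2]{Na}. On a variety of dimension at most $n$, the functor $H^k_c$ vanishes on sheaves for $k>n$ and is right exact for $k=n$.

We need the real form of Braden's theorem \cite{Br}. Let $\mathbb G_m$ act on a real variety $Y$ which is covered by invariant affine open sets. Let $Y^0$ be the fixed locus and $Y^\pm$ the attracting and repelling loci, with their maps $p^\pm:Y^\pm\to Y$ and $q^\pm:Y^\pm\to Y^0$.

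\begin{lemma}\label{braden}
For an $\bR_{>0}$-equivariant complex $X$, the natural map $q^-_*p^{-!}X\to q^+_!p^{+*}X$ is an isomorphism.
\end{lemma}
\begin{proof}
The claim is local on $Y^0$ and compatible with closed embeddings. So we may assume that $Y=V^+\times V^-\times V^0$ is a vector space, decomposed by the sign of the weights. Choose proper semi-algebraic functions $a:V^+\to\bR_{\geq0}$ and $b:V^-\to\bR_{\geq0}$, homogeneous of weights $1$ and $-1$, which vanish only at the origin. Pushing forward, we may replace $Y$ by $\bR_{\geq0}^2\times V^0$.

If $X$ is supported on an axis, the claim is \cite[Proposition 3.7.5]{KS}. So assume that $X$ vanishes on both axes. Then the target is zero, and $X$ is pulled back from $\bR_{\geq0}\times V^0$ along $ab$. The quadrant and its open subset $\{a>0\}$ are both homeomorphic to $\bR_{\geq0}\times\bR$ over $\bR_{\geq0}$. Hence the cohomology with supports in $\{a=0\}$, which is the source, is zero too.
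\end{proof}

\section{Spectral side}\label{s:spectral}

\subsection{Notation related to root structure}\label{ss:roots}
Fix a minimal parabolic subgroup with Levi factor $L_\emptyset=Z_G(A)$ and unipotent radical $N$. Let $\mathrm W$ be the little Weyl group and put $2\rho=\sum_{\alpha>0}m_\alpha\alpha$. Let $\alpha_i$ be the simple restricted roots, $m_i$ their multiplicities, and $L_i$ the corresponding Levi subgroups. For an indivisible root $\alpha$, put $b_\alpha=(2\alpha)^\vee$ if $2\alpha$ is a root, and $b_\alpha=\alpha^\vee$ otherwise. Put $b_i=b_{\alpha_i}$, and order $\Lambda$ by the cone $\sum\bN b_i$. We compare elements of $\Gamma$, and call them dominant, through their $\Lambda$-components.

We use the following standard facts \cite{Ar,BT}.
\begin{enumerate}
\item[(a)] $M=M^0\cdot A[2]$. So $\pi_0(M)$ is an elementary abelian $2$-group, and it acts trivially on $H^*(BM^0)$.
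\item[(b)] If $2\alpha$ is a root, then $m_\alpha$ is even and $m_{2\alpha}$ is odd.
\item[(c)] $b_i(-1)\in M^0$ if $m_i\neq1$. If $G$ is simply connected, the $b_i$ form a basis of $\Lambda$, and the $b_i(-1)$ with $m_i=1$ form a basis of $\pi_0(M)$.
\end{enumerate}
Let $o_i\in\widehat M$ be the orientation character of the root space of $\alpha_i$. Then $o_i(\lambda(-1))=(-1)^{m_i\pr{\alpha_i}\lambda}$, so (c) gives
\begin{equation}\label{even}
\pr{\alpha_i}{b_j}\text{ is even if $m_i$ is odd and $m_j\neq1$.}
\end{equation}

The integrality condition of the introduction is the existence of $\varrho\in X^*(A)$ such that $\varrho-\rho$ is $\mathrm W$-invariant. When it holds we fix such a $\varrho$.

Call $G$ \emph{ample} if two conditions hold. First, $G=(G'\rtimes A')\times Z$, where $G'$ is simply connected, $A'$ is a split torus acting through the maximal split torus of $G'_{\mathrm{ad}}$, and $Z$ is an anisotropic torus. Second, there are $\omega_i\in\Lambda$ with $\pr{\alpha_j}{\omega_i}=\delta_{ij}$. An ample group satisfies the integrality condition.

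\subsection{The quantum supergroup}\label{ss:U}
For $\gamma=(\lambda,\chi)$ and $\gamma'=(\lambda',\chi')$ in $\Gamma$, put
\[s_i(\gamma)=(-1)^{\pr{\alpha_i}\lambda},\qquad t_i(\gamma)=\chi(b_i(-1)),\qquad \sigma(\gamma)=(-1)^{\pr\varrho\lambda},\]
\[\beta(\gamma,\gamma')=(-1)^{\pr\varrho\lambda\pr\varrho{\lambda'}}\chi(\lambda'(-1)).\]
We call $\pr\varrho\lambda$ modulo $2$ the parity of $\gamma$. If $m_i$ is odd, put $p_i=\frac12(1-s_it_i)$ and $p_i'=\frac12(1-t_i)$.

Let $\U^0$ be the Hopf algebra of functions on $\Gamma$ generated by the characters $\Gamma\to\{\pm1\}$ and the linear functions on $\Lambda$. The algebra $\U$ is generated by $\U^0$ and the following homogeneous elements. They satisfy $\varphi z=z\varphi(\,\cdot+\deg z)$ for $\varphi\in\U^0$.
\[\begin{array}{lll}
m_i\text{ even:}& e_i,f_i&\text{of degree }(\pm\alpha_i^\vee,0);\\
m_i\text{ odd:}& e_i,f_i&\text{of degree }(\pm2\alpha_i^\vee,0),\\
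& E_i,F_i&\text{of degree }(\pm\alpha_i^\vee,o_i);\\
m_i=1\text{, in addition:}& E_i',F_i'&\text{of degree }(\pm\alpha_i^\vee,0).
\end{array}\]
The generators $e_i,E_i,E_i'$ are \emph{raising}, and $f_i,F_i,F_i'$ are \emph{lowering}. The capital letters are \emph{odd}, and they are exactly the generators of odd parity. In the relations, terms with non-existent generators are omitted.
\begin{enumerate}
\item[(R1)] The odd generators of index $i$ square to zero and anticommute, except that
\[E_iF_i+F_iE_i=p_i,\qquad E_i'F_i'+F_i'E_i'=p_i'.\]
\item[(R2)] $[e_i,E_i]=[f_i,F_i]=0$, $[e_i,F_i]=(1-p_i)E_i$ and $[f_i,E_i]=(1-p_i)F_i$. The same relations hold with $E_i',F_i',p_i'$ in place of $E_i,F_i,p_i$.
\item[(R3)] $[e_i,f_i]=h_i$, where $h_i=\pr{\alpha_i}\lambda$ if $m_i$ is even, and otherwise
\[h_i=\tfrac12\big(\pr{\alpha_i}\lambda-p_i[E_i,F_i]-p_i'[E_i',F_i']\big).\]
\item[(R4)] $xy=\beta(\deg x,\deg y)\,yx$ if $x$ is raising, $y$ is lowering, and their indices differ.
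\end{enumerate}
Brackets are ordinary commutators. The signs in (R4) can be computed with $\rho$, so $\U$ is defined for every $G$. No Serre relations are imposed. The category $\Rep(\U)$ consists of the finite-dimensional $\Gamma$-graded modules on which $\U^0$ acts through the grading.

Let $\U^\pm$ be the subalgebras generated by the raising and by the lowering generators. Then $\U=\U^-\U^0\U^+=\U^+\U^0\U^-$. The \emph{height} of an element of $\U^\pm$ of degree $\pm\sum n_i\alpha_i^\vee$ is $\sum n_i$.

Suppose that $\varrho$ exists. Put $K_x=\beta(\deg x,\cdot)$ for $x$ raising and $K_y=\beta(\cdot,\deg y)$ for $y$ lowering. Thus $K_{E_i}=\sigma s_i$, $K_{E_i'}=\sigma$ and $K_{F_i}=K_{F_i'}=\sigma t_i$. Define
\begin{equation}\label{coproduct}
\Delta(z)=z\otimes1+K_z\otimes z\quad(z\text{ odd}),\qquad
\Delta(e_i)=e_i\otimes1+1\otimes e_i+\sum_xK_xx\otimes x,
\end{equation}
where $x$ runs over the odd raising generators of index $i$. Define $\Delta(f_i)$ in the same way from the lowering generators. A direct computation, using $K_{E_i}K_{F_i}=1-2p_i$ and $K_{E_i'}K_{F_i'}=1-2p_i'$, shows that these formulas respect the relations. So $\U$ is a Hopf algebra. The antipode sends an odd generator $z$ to $-K_zz$ and an even one to its negative. Its square is conjugation by $\sigma$.

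For a single odd pair, (R1)--(R3) are, up to signs, the relations of Lusztig's form of quantum $\mathfrak{sl}_2$ at $q=\sqrt{-1}$, with $e_i$ and $f_i$ the second divided powers \cite{Lu}. We will not use this.

\subsection{Modules in rank one}\label{ss:rank one modules}
Let $\U_i$ be the Hopf algebra attached in the same way to $L_i$. The functions $p_i$ and $p_i'$ are central idempotents in it, and they decompose $\Rep(\U_i)$ into \emph{sectors}. The elements $e_i,h_i,f_i$ form an $\mathfrak{sl}_2$-triple. Where $p_i=1$, the pair $E_i,F_i$ generates a $2\times2$ matrix algebra commuting with this triple. Where $p_i=0$, it generates the exterior algebra of the standard representation. The same holds for the primed pair.

So a simple module is a simple Clifford module tensored with a simple $\mathfrak{sl}_2$-module. It is determined by its highest weight, and also by its lowest weight. A non-zero weight vector killed by the raising generators has $\pr{\alpha_i}\lambda\geq0$, and one killed by the lowering generators has $\pr{\alpha_i}\lambda\leq0$.

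The \emph{Steinberg sector} is the one in which every odd pair generates a matrix algebra. It is semisimple. If $m_i$ is even it is the whole category. A weight is of \emph{Steinberg type} if it lies in the Steinberg sector for every $i$.

\subsection{Dual group}\label{ss:dual}
Let $\Gamma_0\subset\Gamma$ be the subgroup on which all the $p_i$ and $p_i'$ vanish. By \eqref{even} it contains the degrees of the $e_i$. A module on which the odd generators act by zero has its weights in $\Gamma_0$, and on it the $e_i,f_i$ satisfy the Chevalley relations. Such modules are therefore the representations of a reductive group $\check H$ with weight group $\Gamma_0$, simple roots $\deg e_i$, simple coroots $h_i$, and Weyl group $\mathrm W$. This group may be disconnected. Let $V_\eta$ be its irreducible representation of highest weight $\eta$. Let $\cZ\subset\Rep(\check H)$ consist of the representations whose weights have trivial $\widehat M$-component.

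The graded character of $\fq$ was prescribed in the introduction; its weights are taken to have trivial $\widehat M$-component. We write $\fq^d$ for the part of degree $d$. The roots of $\check H$ have even parity, so parity is constant on an irreducible representation. By (b), once $\fq^d$ is known to exist, it has parity $d$.

\section{Constructible side}\label{s:constructible}

From now until Section \ref{ss:change} we assume that $G$ is ample.

\subsection{Weight functors}
Write $\Gr^\lambda$ for the $G(\cO)$-orbit of $t^\lambda$. The orbits are indexed by the antidominant $\eta\in\Lambda$. The orbit $\Gr^\eta$ has dimension $-2\pr\rho\eta$, and its closure lies in the union of the orbits indexed by $\eta'\geq\eta$ \cite[\S3]{Na}.

The stabilizer of $t^\eta$ is homotopy equivalent to the real points of the centralizer of $\eta$. Its component group is the quotient of $\pi_0(M)$ by the $b_i(-1)$ with $\pr{\alpha_i}\eta=0$. So the irreducible equivariant local systems are indexed by the antidominant $\gamma=(\eta,\chi)$ such that $t_i(\gamma)=1$ whenever $\pr{\alpha_i}\eta=0$. We normalize the perverse $t$-structure by placing local systems on $\Gr^\eta$ in degree $\pr\varrho\eta$.

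For a standard Levi subgroup $L$, hyperbolic localization gives the constant term functor $\CT_L=q^+_!p^{+*}:\cD\to\cD_L$. These functors are transitive. Put $S^\nu=N(\cK)t^\nu$ and $T^\nu=N^-(\cK)t^\nu$.

\begin{prop}
For $X\in\cC$, the group $H^k_c(S^\nu,X)$ vanishes unless $k=\pr\varrho\nu$. The functors $\CT_L$ are $t$-exact and conservative.
\end{prop}
\begin{proof}
The argument is that of \cite[\S3]{MV} and \cite[\S8]{Na}. For $\lambda$ dominant, the complex dimension estimates give $\dim(S^\nu\cap\Gr^\lambda)\leq\pr\rho{\lambda+\nu}$ and $\dim(T^\nu\cap\Gr^\lambda)\leq\pr\rho{\lambda-\nu}$. The first gives the vanishing for $k>\pr\varrho\nu$. The second gives it for $k<\pr\varrho\nu$, by Lemma \ref{braden}. So $\CT_{L_\emptyset}$ is $t$-exact. It is conservative because $S^\eta\cap\overline{\Gr^\eta}$ is a point for $\eta$ antidominant. The claim for other $L$ follows by transitivity.
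\end{proof}

The group $\pi_0(M)$ acts on $H^{\pr\varrho\nu}_c(S^\nu,X)$. Let $\bF_{(\nu,\chi)}(X)$ be its $\chi$-eigenspace, and put $\bF=\bigoplus_{\gamma\in\Gamma}\bF_\gamma$. This functor is exact and faithful, and $\bF=\bF_L\circ\CT_L$. The simple object indexed by $\gamma$ has lowest weight $\gamma$.

\subsection{Fusion}
Let $\Gr^{(2)}\to\bR$ be the Beilinson--Drinfeld Grassmannian of modifications at the points $0$ and $x$. Consider the convolution space in which one modifies first at $0$ and then at $x$. For $X,Y\in\cD$, let $X\circledast Y$ be the direct image in $\Gr^{(2)}$ of the twisted product of $X$ and $Y$. It equals $X\boxtimes Y$ over $x\neq0$ and $X\star Y$ over $x=0$.

The convolution space, with its sheaf, is locally a product with the base, and it is proper over $\Gr^{(2)}$. Hence, over $\bR_{\geq0}$, the complex $X\circledast Y$ is the $*$-extension of its restriction to $x>0$. The same holds for iterated convolutions of such families, and for three points over the chamber $x_1\leq x_2\leq x_3$.

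\begin{prop}\label{fusion}
\begin{enumerate}
\item The functors $\CT_L$ and $\bF$ are monoidal, compatibly with transitivity. Convolution is $t$-exact.
\item The categories $\cD$ and $\cC$ are rigid. The dual of the $!$-extension of a local system from $\Gr^\lambda$ is the $*$-extension of a local system from $\Gr^{-\lambda}$.
\item There is a monoidal dg functor $\psi:\cD\otimes\cD\to\cD$ with $\psi(X\boxtimes\one)\simeq X\simeq\psi(\one\boxtimes X)$. It induces a braiding $c$ on the homotopy category of $\cD$.
\item For $v\in\bF_\gamma(X)$ and $v'\in\bF_{\gamma'}(Y)$ we have
\[c(v\otimes v')\in\beta(\gamma,\gamma')\,v'\otimes v+\sum_{\kappa>\gamma'}\bF_\kappa(Y)\otimes\bF(X).\]
\end{enumerate}
\end{prop}
\begin{proof}
(1) The functor $q^+_!p^{+*}$ commutes with restriction to fibers and with external products. By Lemma \ref{braden} it also commutes with $*$-extension from $x>0$. So the K\"unneth isomorphism extends uniquely to an isomorphism $\CT_L(X\circledast Y)\simeq\CT_L(X)\circledast\CT_L(Y)$ over $\bR_{\geq0}$. Associativity and transitivity can be checked over the open chamber, where they are clear. In particular, the cohomology of $X\circledast Y$ along the semi-infinite orbits is a constant sheaf on $\bR_{\geq0}$. Parallel transport from $x>0$ is the monoidal structure on $\bF$. Convolution is $t$-exact because $\CT_{L_\emptyset}$ detects perversity.

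(2) The projection and the multiplication $\Gr\widetilde\times\Gr\to\Gr$ are locally trivial fibrations. They are proper on the support of the twisted sheaf attached to $Y$, and this sheaf is locally constant in both families. So the right adjoint of $-\star Y$ is $-\star Y^\vee$, compatibly with left convolution, where $Y^\vee$ is the Verdier dual of the pullback of $Y$ by inversion. Thus $Y^\vee$ is a dual of $Y$. The other side is symmetric. By (1), duals of perverse sheaves are perverse.

(3) Equivariant sheaves on $\Gr^{(2)}$ over $\bR_{\geq0}$ form a monoidal dg category under fiberwise convolution, and restriction to a fiber is monoidal. The objects $X\circledast Y$ are $*$-extensions of constant families, and so are their convolutions. They therefore generate a monoidal subcategory, which restriction to $x=1$ identifies with $\cD\otimes\cD$. Restriction to $x=0$ then gives $\psi$. The braiding is the composite $X\star Y\simeq\psi(X\boxtimes Y)\simeq Y\star X$; see \cite{JS}.

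(4) By construction, $\bF(c)$ is the Koszul flip, followed by parallel transport in the cohomology of $Y\circledast X$ from $x<0$ to $x>0$. The preimage of a semi-infinite orbit in the convolution space is stratified by the twisted products $S^\nu\widetilde\times S^{\nu'}$, and the strata with large $\nu$ are open. So the transport can only raise $\nu$. Over $x\neq0$ a stratum is identified with $S^\nu\times S^{\nu'}$ by letting $t^\nu$ act at the point $x$, where it is homotopic to $\nu(\on{sgn}x)$. So the transport on a stratum is the action of $\nu(-1)$ on $\bF(X)$.
\end{proof}

\subsection{Standard sheaves}
For $\gamma$ regular antidominant, let $\Delta_\gamma$ and $\nabla_\gamma$ be the $!$- and $*$-extensions of the local system indexed by $\gamma$. They lie in ${}^p\cD^{\leq0}$ and ${}^p\cD^{\geq0}$. We write $\Delta^\gamma$ and $\nabla^\gamma$ for the same objects when they are indexed by their highest weight. Thus $\Delta_\gamma^\vee=\nabla^{-\gamma}$ and $(\Delta^\gamma)^\vee=\nabla_{-\gamma}$. A bar denotes $\pH^0$, as in $\bar\Delta_\gamma$.

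The next lemma uses the stabilization of orbits to semi-infinite orbits, as in \cite{An}.

\begin{lemma}\label{stalk}
Let $X\in\cC$ and $\kappa\in\Gamma$. For $\gamma$ sufficiently antidominant,
\[\dim\Hom(X\star\Delta_\gamma,\nabla_{\gamma+\kappa})=\dim\bF_\kappa(X).\]
\end{lemma}
\begin{proof}
Let $Z$ be the support of $X$, and let $\gamma=(\eta,\chi)$. For $\mu$ sufficiently antidominant, each non-empty $S^\nu\cap Z$ lies in the affine space $t^\mu N(\cO)t^{\nu-\mu}$, and $\nu-\mu$ is dominant. So $t^{-\mu}y\in\Gr^{\nu-\mu}$ for $y\in S^\nu\cap Z$. Hence the fiber of $Z\widetilde\times\Gr^\eta\to\Gr$ over $t^\mu$ is $S^{\mu-\eta}\cap Z$. On the affine space containing this fiber, the local system coming from $\Delta_\gamma$ is constant, with $M$ acting by $\chi$. So the stalk of $X\star\Delta_\gamma$ at $t^\mu$ is $H^*_c(S^{\mu-\eta},X)\otimes\chi$, placed in degree $\pr\varrho\mu$. The lemma follows by adjunction.
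\end{proof}

We now compute the weights of $\Delta_\gamma$ along a simple root. Let $\eta$ be antidominant and write $s_{\alpha_i}\eta=\eta+nb_i$. Put $m=m_i$ and $m'=m_{2\alpha_i}$, with $m'=0$ if $2\alpha_i$ is not a root.

\begin{lemma}\label{tree}
For $0\leq j\leq n$, the intersection $S^{\eta+jb_i}\cap\Gr^\eta$ is the same for $G$ as for $L_i$. It has the form $Y_j\setminus Y_{j-1}$ for $j<n$, and $Y_n$ for $j=n$. Here $Y_{-1}=\emptyset$, and $Y_j$ is an affine space with orientation character $jo_i$. Its dimension is $jm$ if $m'=0$, and $\lfloor j/2\rfloor m+jm'$ otherwise. For $j<n$, equivariant local systems on $\Gr^\eta$ are constant on the intersection.
\end{lemma}
\begin{proof}
A point of the intersection lies in $T^{\eta'}$ with $\eta\leq\eta'\leq\eta+jb_i$. Under a cocharacter with centralizer $L_i$, its two limits therefore lie in the same component of $\Gr_{L_i}$. So the point is fixed.

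Now view a component of $\Gr_{L_i}$ as a set of vertices of the Bruhat--Tits tree. Then $\Gr^\eta$ is a sphere and $S^\nu$ is a horocycle. The horocycle through $t^{\eta+jb_i}$ meets the corresponding ball in an orbit $Y_j$ of a filtration subgroup of $N(\cK)$. It is an affine space built from the affine root groups of the last $j$ walls before $t^{\eta+jb_i}$. These have dimension $m$ if $m'=0$, and alternately $m'$ and $m+m'$ otherwise. For $j<n$ the horocycle meets the next smaller ball in a copy of $Y_{j-1}$, and it meets the sphere inside the affine space $N^-(\cO)t^\eta$.
\end{proof}

We have $H^*_c(Y_j\setminus Y_{j-1})=H^*_c(Y_j)\oplus H^*_c(Y_{j-1})[-1]$. Put $x=e^{(b_i,0)}$ and $y=e^{(b_i,o_i)}$, and let $z^k$ record $\pH^{-k}$. In the weights $\eta+jb_i$ with $j<n$, the graded character of $\Delta_\gamma$ is thus $e^\gamma$ times
\[\frac{1+z^{m-1}x}{1-y}\quad\text{if }m'=0,\qquad\frac{(1+z^{m/2}x)(1+z^{m/2+m'-1}x)}{1-x^2}\quad\text{if }m'\neq0.\]
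In all cases this series has the form
\begin{equation}\label{GK}
u_i\cdot\prod_d(1+z^{d-1}x),
\end{equation}
where $u_i$ is its value at $z=0$, and $d$ runs over the degrees prescribed for the weight $b_i$ in $\fq$.

\subsection{Real rank one}

\begin{prop}\label{rank one}
For $L=L_i$, the functor $\bF$ lifts to a monoidal equivalence $\cC_L\simeq\Rep(\U_i)$. In the Steinberg sector, the objects $\bar\Delta_\gamma$ and $\bar\nabla_\gamma$ of $\cC_L$ are simple.
\end{prop}

\begin{proof}
We drop the index $i$.

\emph{Step 1: geometric operators.} We construct natural endomorphisms of $\bF$ with the degrees and coproducts of Section \ref{ss:U}: an operator $e$ if $m$ is even, $E$ if $m$ is odd, and $E'$ if $m=1$.

Suppose that $m\geq2$. The neutral component of $\Gr_L$ is homotopy equivalent to the loop space of a sphere or of a projective space \cite{Mi}, and its Bruhat cells form a basis of its homology. Exactly one cell has dimension $k=\pr\rho{\alpha^\vee}=m+2m'$. Let $\xi$ be the dual cohomology class. The loop $t^b$ is a product of unipotent elements, so it acts trivially on cohomology. We can therefore extend $\xi$ to a class on $\Gr_L$ invariant under all the $t^\lambda$. On a component, the degrees $\pr\varrho\nu$ differ by at least $2$. So $\bF$ is hypercohomology, and $\xi$ acts on it with degree $(\alpha^\vee,o)$.

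Specialize $\xi$ to the fiber $\Gr_L\times\Gr_L$ of $\Gr_L^{(2)}$ over $x>0$. For reasons of degree, it has components only in bidegrees $(k,0)$ and $(0,k)$. To find them, restrict to the two families $t^\lambda\Gr_L$ (with $\Gr_L$ placed at $x$) and $(t-x)^\lambda\Gr_L$ (with $\Gr_L$ placed at $0$). Near $x$ the loop $t^\lambda$ is homotopic to $1$. Near $0$ the loop $(t-x)^\lambda$ is homotopic to $\lambda(-1)$. So the specialization is $\xi\otimes s^m+1\otimes\xi$. With the Koszul sign, $e=\xi$ for $m$ even and $E=\xi s$ for $m$ odd satisfy \eqref{coproduct}.

Suppose that $m=1$. Let $E'$ be the boundary map in compactly supported cohomology for the closed subset $S^\nu$ of $S^\nu\cup S^{\nu+\alpha^\vee}$. It is defined in the family $\Gr^{(2)}_L$, so the Leibniz rule gives $\Delta(E')=E'\otimes1+\sigma\otimes E'$.

The two-dimensional representation of the factor $\on{SL}_2$ extends to $L$, since $G$ is ample. Let $\mathcal L$ be the orientation local system of its determinant line bundle. Factorization over $x>0$ makes the stalks $\mathcal L_\nu$ into a central extension of $\Lambda$. For $\GL_2$, the Koszul rule for determinant lines shows that the commutator of $(a_1,a_2)$ and $(a_1',a_2')$ is $(-1)^{a_1a_2'+a_2a_1'}$. Hence the commutator of $\alpha^\vee$ with $\nu$ is $s(\nu)$. Also $M$ acts on $\mathcal L_{\alpha^\vee}$ by $o$. Fix a generator $l_0$ of $\mathcal L_{\alpha^\vee}$, and define $E$ by writing the boundary map of $X\otimes\mathcal L$ as $v\otimes l\mapsto Ev\otimes l_0l$. The Leibniz rule gives $\Delta(E)=E\otimes1+\sigma s\otimes E$.

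\emph{Step 2: an auxiliary category.} Let $\cB$ be the category of objects $X\in\cC_L$ with a $\U_i$-module structure on $\bF(X)$ which extends the geometric operators. It is abelian, monoidal and rigid, and it maps faithfully to $\cC_L$ and to $\Rep(\U_i)$. We write products by juxtaposition. The skyscraper sheaves with trivial action are invertible objects of $\cB$. We write $\delta$ for any one of them, possibly a different one at each occurrence.

We define the \emph{basic objects}. The IC-complex of $\Gr^\omega$ is called $W$ if $m$ is even and $V$ if $m$ is odd. If $m=1$, then $\Gr^\omega$ is a circle, and we let $V'$ be given by a M\"obius local system on it. By Lemma \ref{tree}, $\bF$ is two-dimensional on each basic object. For $m\geq2$ the class $\xi$ acts non-trivially on it, because $\overline{\Gr^\omega}$ is a translate of the closure of the $k$-cell. For $m=1$, the operator $E$ is non-zero on $V$ and $E'$ is non-zero on $V'$, while the other operator vanishes. So each basic object lies in $\cB$ in a unique way. A \emph{word} is a product of basic objects and $\delta$'s. Let $\St$ be $\one$, $V$ or $VV'$, according as $m$ is even, odd and at least $3$, or $1$. The object $VV'$ is simple in $\cC_L$, since its two middle weights have $\pr\alpha\lambda=0$ and $t=-1$.

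Suppose that two objects of $\cB$ are simple in both categories, have the same lowest weight, and are generated from it by the geometric operators. Then they are isomorphic in $\cB$. Indeed, the isomorphisms in the two categories can be scaled to agree on the lowest weight, and then they agree everywhere. Therefore, for $Y$ basic, we have in $\cB$
\[\delta Y\simeq Y\delta,\qquad Y^\vee\simeq Y\delta,\qquad VV'\simeq V'V.\]

Let $m$ be odd. Duality gives maps $\iota:\delta\to VV$ and $\pi:VV\to\delta$ in $\cB$. On the middle weight space of $VV$, the kernel and the image of $E$ are the same line. This line is the image of $\iota$ and the kernel of $\pi$. Put $W=\ker\pi/\on{im}\iota$. It is simple in $\cC_L$, and it is the standard representation of $e,h,f$. Since $VV$ has a unique one-dimensional submodule and a unique one-dimensional quotient, we also get $\delta W\simeq W\delta$ and $W^\vee\simeq W\delta$. The zigzag identities split the maps $1\otimes\iota$ and $1\otimes\pi$, so
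\begin{equation}\label{cube}
VVV\simeq\delta V\oplus\delta V\oplus VW.
\end{equation}
If $m=1$ we construct $W'$ from $V'$ in the same way. It is isomorphic to $W$ in $\cC_L$, having the same lowest weight. Multiplying $E'$ by a scalar multiplies the action of $e$ on $W'$ by its square. We choose the scalar so that the isomorphism commutes with $e$. It then lies in $\cB$.

For every $m$, the first fundamental theorem for $\on{SL}_2$ now shows that all module maps between products of $W$'s and $\delta$'s lie in $\cB$. So there are objects $W_n\in\cB$, the symmetric powers, with $W_nW\simeq W_{n+1}\oplus\delta W_{n-1}$. Put $X_n=\St\,W_n$. A word in the Steinberg sector contains $V$ and $V'$, when they exist, an odd number of times each. By \eqref{cube} and its primed version, \emph{such a word is a direct sum in $\cB$ of objects $\delta X_n$}.

\emph{Step 3: the Steinberg sector of $\cC_L$.} The sectors are direct summands of $\cC_L$. Indeed, for $m$ odd, $s$ is constant on components, and $t$ is the action of the central element $\alpha^\vee(-1)$.

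We show by induction that $X_n$ is simple in $\cC_L$. If $X_{n+1}$ is not simple, it has a simple subobject or quotient $\delta X_k$ with $k\leq n$. The product of the odd raising generators, which is $1$ if there are none, is non-zero on the lowest weight vector of $\delta X_k$. On $X_{n+1}$ it is non-zero only in weights congruent to the lowest weight modulo $\deg e$. So $k\neq n$. For $k<n$, maps between $\delta X_k$ and $X_nW$ correspond to maps between $\delta X_kW^\vee$ and $X_n$. By induction these two objects are semisimple in both categories, so the spaces of maps have the same dimension in both. They are accounted for by the summand $\delta X_{n-1}$ of $X_nW$, a contradiction.

Lemma \ref{tree} bounds $\dim\bF(\bar\Delta_\gamma)$ on the orbit of $X_n$. The bound is $n+1$, $2(n+1)$ or $4(n+1)$, according as $m$ is even, odd and at least $3$, or $1$. This is $\dim\bF(X_n)$. So $\bar\Delta_\gamma$, and dually $\bar\nabla_\gamma$, is simple in the Steinberg sector. Now $\Ext^1(\bar\Delta_\gamma,Y)=0$ for $Y$ simple, unless the orbit of $Y$ is strictly larger, and the dual statement holds for $\bar\nabla_\gamma$. Hence the sector is semisimple.

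\emph{Step 4: conclusion.} We have shown that $\St$ is projective in $\cC_L$ and in $\Rep(\U_i)$. Moreover, for a word $Y$ the space $\Hom(\St,Y)$ is the same in $\cB$, $\cC_L$ and $\Rep(\U_i)$. By duality the same is true of $\Hom(\St\,Y,\St\,Y')$ for words $Y,Y'$.

In both categories the objects $\St\,Y$ are projective, and they generate. Indeed, any $X$ is a quotient of $\St\,\St^\vee X$. This is the sum of the objects $\St\,X'$ over the composition factors $X'$ of $\St^\vee X$. Each $X'$ is a composition factor of a word with the same lowest weight. So the two categories have the same generating projectives, compatibly with $\bF$, and they are equivalent. The formulas \eqref{coproduct} hold on products of these projectives, hence on all products.
\end{proof}

\section{Main results}\label{s:main}

\subsection{Geometric Satake equivalence}
By Proposition \ref{rank one} and the functors $\CT_{L_i}$, all the generators of $\U$ act naturally on $\bF$. They satisfy (R1)--(R3) and \eqref{coproduct}. We often write $X$ for $\bF(X)$. The following lemma adapts an argument of Braverman and Gaitsgory \cite{BG}.

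\begin{lemma}\label{generation}
The space $\bar\Delta^\gamma$ is generated from its highest weight vector by the lowering generators. The space $\bar\Delta_\gamma$ is generated from its lowest weight vector by the raising generators.
\end{lemma}
\begin{proof}
The two cases are proved in the same way, and we treat the first. Let $\gamma=(\lambda,\chi)$ and $\nu\neq\lambda$, and put $r=\pr\rho{\lambda+\nu}$. The weight space $\nu$ is $H^r_c(S^\nu\cap\Gr^\lambda)$, with coefficients in our local system. Let $\zeta$ be a homogeneous covector on it which kills the images of all the lowering generators. We must show that $\zeta=0$.

Let $\pi_i:S^\nu\to\Gr_{L_i}$ be the projection. Let $C_i$ be the closure of the $L_i(\cO)$-orbit of $t^\nu$ if $\pr{\alpha_i}\nu\geq0$, and the empty set otherwise. The covector $\zeta$ factors through a quotient $\U_i$-module with weights $\leq\nu$. By Proposition \ref{rank one}, this is a quotient of $\CT_{L_i}\bar\Delta^\gamma$ supported on $C_i$. So $\zeta$ kills the image of $H^r_c(O_i)$, where $O_i\subset S^\nu\cap\Gr^\lambda$ is the open set on which $\pi_i\notin C_i$. It remains to see that the complement of $\bigcup O_i$ has dimension less than $r$, for then these images span.

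If not, the complexification of the complement contains a dense open subset of a complex Mirkovi\'c--Vilonen cycle. The class of that cycle is a non-zero covector of weight $\nu$ on the irreducible representation of highest weight $\lambda$ of the Langlands dual group \cite{MV}. For each $i$, this covector factors through a quotient of the complex constant term which is supported on the complexification of $C_i$. That is a quotient representation of the dual Levi subgroup with weights $\leq\nu$. Every absolute simple root belongs to some $L_i$. So the covector kills the images of all simple lowering operators, which is impossible for $\nu\neq\lambda$.
\end{proof}

\begin{lemma}\label{representable}
Let $X\in\cC$ and $\kappa\in\Gamma$. Let $\gamma$ be sufficiently antidominant, and let $w\in\bar\Delta_\gamma$ and $v\in\bar\Delta^{\kappa-\gamma}$ be the lowest and highest weight vectors. Then $w\otimes v$ generates $\bar\Delta_\gamma\star\bar\Delta^{\kappa-\gamma}$, and evaluation on it is an isomorphism
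\[\Hom(\bar\Delta_\gamma\star\bar\Delta^{\kappa-\gamma},X)\simeq\bF_\kappa(X).\]
\end{lemma}
\begin{proof}
By Lemma \ref{generation}, the raising generators produce $\bar\Delta_\gamma\otimes v$ from $w\otimes v$. The lowering generators then produce everything, by induction on the weight of the second factor. So evaluation is injective. Its source is $\Hom(X^\vee\star\Delta_\gamma,\nabla_{\gamma-\kappa})$, which has dimension $\dim\bF_\kappa(X)$ by Lemma \ref{stalk}.
\end{proof}

\begin{thm}\label{abelian}
The functor $\bF$ lifts to a monoidal equivalence $\cC\simeq\Rep(\U)$.
\end{thm}
\begin{proof}
\emph{The relations.} Let $x$ be raising and $y$ lowering, with different indices. In the notation of Lemma \ref{representable}, \eqref{coproduct} and weight considerations give
\[xy(w\otimes v)=\beta(\gamma,\deg y)\,xw\otimes yv,\qquad yx(w\otimes v)=\beta(\gamma+\deg x,\deg y)\,xw\otimes yv.\]
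Every weight vector is an image of some $w\otimes v$, so (R4) holds.

\emph{Full faithfulness.} By Lemma \ref{representable}, the submodule generated by a weight vector of $X$ is the image of a morphism in $\cC$. So every submodule is a subobject. Applying this to graphs shows that the functor is fully faithful. Its image is closed under subquotients.

\emph{Claim: a homogeneous element of $\U^\pm$ which kills $\cC$ kills $\Rep(\U)$.} We treat $\U^+$. Let $D$ be a counterexample of minimal height, acting non-trivially on $Y\in\Rep(\U)$. Fix $i$. Let $\mathbf K\subset\U^+$ be the subalgebra generated by the spaces $\ad(\U_i^+)x$, for the raising generators $x$ of index different from $i$. By (R4), the lowering generators of index $i$ kill each such $x$ in the adjoint action. So $\mathbf K$ is stable under $\ad(\U_i)$. Also $\U^+=\mathbf K\U_i^+$. Write $D=\sum k_uu$ with $k_u\in\mathbf K$, where $u$ runs over the monomials $E_i^aE_i'^{a'}e_i^n$ with $a,a'\leq1$.

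Let $Z\in\cC$ be simple, with a lowest weight vector $w$ whose weight is very antidominant and of Steinberg type. The vectors $uw$ that we need are linearly independent, by Section \ref{ss:rank one modules}. View $\bar Z=\U_i^+w$ as a quotient $\U^0\U^+$-module of $Z$. The generators of index different from $i$ kill $\bar Z$, so an element $k\in\mathbf K$ acts on $X\otimes\bar Z$ as $k\otimes1$. Apply $D$ to $X\otimes w$ for $X\in\cC$, and examine the components in $X\otimes uw$ in order of decreasing height of $u$. We find that every $k_u$ kills $\cC$.

By minimality, $D$ acts on $Y$ as $k_1\in\mathbf K$. For a lowering generator $y$ of index $i$, the element $\ad(y)k_1\in\mathbf K$ kills $\cC$ and has smaller height, so it kills $Y$. This holds for every $i$. Thus $D$ is a non-zero vector in the finite-dimensional module $\on{End}(Y)$, killed by all the lowering generators. Its weight must be antidominant. But it is a non-empty sum of positive coroots. This proves the claim.

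Fix $n$. The elements of $\U^\pm$ of height at most $n$ form a finite-dimensional space, so a single object $X\in\cC$ detects whether they kill $\cC$. For $D\in\U^+$ we have $D(w\otimes v)=Dw\otimes v$, and for $D\in\U^-$ we have $D(w\otimes v)=\pm w\otimes Dv$. So Lemma \ref{representable} and the claim give:

$(*)$ If $\gamma$ is sufficiently antidominant, a homogeneous element of $\U^+$ of height at most $n$ which kills $w\in\bar\Delta_\gamma$ kills $\Rep(\U)$. The same holds for $\U^-$ and $v\in\bar\Delta^{\kappa-\gamma}$.

\emph{Essential surjectivity.} Let $Y\in\Rep(\U)$, and let $y\in Y$ have weight $\kappa$. Take $n$ larger than the difference of the heights of any two weights of $Y$, and take $\gamma$ as in $(*)$. Then the annihilator of $w$ in $\U^+$ kills $Y$. So there is a linear map
\[\phi:\bar\Delta_\gamma\to Y,\qquad\phi(Dw)=\beta(\deg D,\kappa-\gamma)\,Dy\quad(D\in\U^+).\]
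As a vector of weight $\kappa-\gamma$ in the module $\Hom_\bC(\bar\Delta_\gamma,Y)$, it is killed by the raising generators. Conversely, a homogeneous vector killed by the raising generators is determined by its value on $w$. So its weight differs from $\kappa-\gamma$ by a difference of weights of $Y$.

Put $P=\U^-\phi$, and let $P'\subset\bar\Delta^{\kappa-\gamma}\oplus P$ be the submodule generated by $(v,\phi)$. If $P'\cap P\neq0$, it contains a non-zero vector $D\phi$ killed by the raising generators, with $D\in\U^-$ and $Dv=0$. By the last paragraph $D$ has height at most $n$, and this contradicts $(*)$. So $P'\simeq\bar\Delta^{\kappa-\gamma}$, and its quotient $P$ lies in $\cC$. The evaluation map $P\otimes\bar\Delta_\gamma\to Y$ has $y$ in its image. Hence $Y$ is a quotient of an object of $\cC$, and so lies in $\cC$.
\end{proof}

On $\cZ$ the braiding is the symmetry $v\otimes v'\mapsto\beta(\gamma,\gamma')v'\otimes v$ of super vector spaces. Indeed, this is a module map. By Proposition \ref{fusion}(4), it agrees with $c$ on the product of a lowest and a highest weight vector, and that vector generates a product of two irreducible representations.

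\subsection{The Steinberg block}
Since $G$ is ample, there is a weight $\varsigma=(\lambda,\chi)$ of Steinberg type such that $\pr{\alpha_i}\lambda$ is the number of odd raising generators of index $i$. Let $\St$ now be the dual of the simple object with lowest weight $-\varsigma$. Put $\St_\eta=V_\eta\otimes\St$ for $\eta\in\Gamma_0$ dominant. The highest weights of Steinberg type are exactly the weights $\varsigma+\eta$.

We will use the following remark twice. \emph{If every element of an orbit $\mathrm W\nu\subset\Lambda$ is $>0$ or $<0$, then the orbit meets $-\bN b_i$ for some $i$.} Indeed, take a positive element of minimal height. Some simple reflection $s_{\alpha_i}$ lowers its height and therefore makes it negative. So it is a multiple of $b_i$.

\begin{prop}\label{steinberg}
The objects $\St_\eta$ are simple, and they generate a direct summand of $\cD$. There is no $\Ext^1$ between them.
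\end{prop}
\begin{proof}
The first part is Steinberg's tensor product argument. Let $u\in V_\eta\otimes\St$ be a weight vector killed by the raising generators. The span of its second components is killed by the odd raising generators and is stable under the $e_i$. If this span were larger than the highest weight line, it would contain a vector that some $e_i$ maps onto that line. But the highest weight vector of $\St$ generates a simple $\U_i$-module on which $e_i$ is zero. So $u$ is the product of the two highest weight vectors. The same argument applies to the lowest weight of the dual module. Hence $\St_\eta$ is simple.

For the second part we use the central elements of Drinfeld \cite{Dr}. For $Y\in\cD$, take the partial trace over $\St$ of $c_{Y,\St}\circ c_{\St,Y}$, using the pivot $\sigma$. This is a natural endomorphism of $Y$, compatible with shifts. Let $Y$ be simple with highest weight $\gamma'$. By Proposition \ref{fusion}(4), the endomorphism is the scalar
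\[\sum_\gamma\theta(\gamma)\dim\bF_\gamma(\St),\qquad\theta(\gamma)=\sigma(\gamma)\beta(\gamma,\gamma')\beta(\gamma',\gamma).\]
The character $\theta$ takes the values $1$, $-s_it_i(\gamma')$ and $-t_i(\gamma')$ on the degrees of $e_i$, $E_i$ and $E_i'$. Every odd generator acts non-trivially on $\St$. So the scalar has absolute value $\dim\bF(\St)$ exactly when $\gamma'$ is of Steinberg type. Hence there are no maps, in any degree, between the $\St_\eta$ and the other simple objects.

Finally, $\Ext^1(\St_\mu,\St_\eta)=\Hom(V_\mu,V_\eta\otimes\bE)$ for some representation $\bE$ of $\check H$. If $\kappa$ is a weight of $\bE$, then $\Ext^1(\St_{\eta+\kappa},\St_\eta)\neq0$ for $\eta\gg0$. This forces the two orbits to be distinct and comparable. By the remark above, if $\bE\neq0$ we may take $\kappa$ in $-\bN b_i$. Then $\St_{\eta+\kappa}$ is a subobject of $\bar\nabla^{\varsigma+\eta}/\St_\eta$. But by Lemma \ref{tree} and Proposition \ref{rank one}, the weight spaces of $\bar\nabla^{\varsigma+\eta}$ in the direction $b_i$ form a simple $\U_i$-module. So they lie in $\St_\eta$, a contradiction.
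\end{proof}

\subsection{Formality}
The inclusion $\cC\subset\cD$ extends to a monoidal functor $\Ind D^b(\cC)\to\Ind\cD$. Let $\cR$ be the image of $\one$ under its right adjoint. This is an algebra in degrees $\geq0$, and
\[\RHom_\cD(X,Y)=\RHom_\cC(X,Y\otimes\cR)=\RHom_\cC(X,\cR\otimes Y).\]
We have $H^0(\cR)=\one$ and $H^1(\cR)=0$, because $D^b(\cC)\to\cD$ is bijective on $\Hom$ and $\Ext^1$ and injective on $\Ext^2$ \cite[\S3.1]{BBD}. An algebra map $\cS\to\cR$ defines a $\cC$-linear functor
\[\Phi:D^\U_\perf(\cS)\to\cD,\qquad\Phi(X\otimes\cS)=X.\]
If $\cS\to\cR$ is an isomorphism, then $\Phi$ is an equivalence.

\begin{prop}\label{formality}
Let $\fq'=\bigoplus\fq'^d$ be a graded object of $\cZ$ such that $\fq'^d$ has parity $d$. Any family of maps $\fq'^d\to\one[d]$ in $\cD$ extends to an algebra map $\Sym(\fq')\to\cR$.
\end{prop}
\begin{proof}
Let $\mathsf A$ be the image of $\one$ under the right adjoint of $\Ind D^b(\cZ)\to\Ind\cD$. It is a dg algebra in the symmetric monoidal category $\Ind\cZ$, and it maps to $\cR$. On $\cZ\times\cZ$ the functor $\psi$ is the tensor product, made monoidal by the symmetry. Applying $\psi$ to the augmented algebra $\mathsf A\boxtimes\mathsf A$ therefore gives a map of algebras $\mu:\mathsf A\otimes\mathsf A\to\mathsf A$. On cohomology, $\mu$ is the identity on each factor.

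By the parity assumption, the polynomial algebra $\Sym(\fq')$ is the free commutative algebra on $\fq'$ in this category. Its Koszul dual is a finite-dimensional commutative algebra, with augmentation ideal $\mathfrak m$. Algebra maps $\Sym(\fq')\to\mathsf A$ are given by invariant Maurer--Cartan elements of $\mathfrak m\otimes\mathsf A$. The given maps form such an element modulo $\mathfrak m^2$.

Suppose that $\tau$ is a solution modulo $\mathfrak m^n$, with $n\geq2$. Let $\on{ob}(\tau)$ be the obstruction to lifting it modulo $\mathfrak m^{n+1}$. Solutions up to gauge equivalence, and their obstructions, are functorial for algebra maps and invariant under quasi-isomorphisms \cite{GM}. Given two solutions, $\tau\otimes1+1\otimes\tau'$ is a solution for $\mathsf A\otimes\mathsf A$, since $\mathfrak m$ is commutative. Its image under $\mu$ has the sum of the linear terms, and it has obstruction $\on{ob}(\tau)+\on{ob}(\tau')$. Scaling the generators of $\mathfrak m$ by $a\in\bC$ multiplies the linear term by $a$ and the obstruction by $a^n$.

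Choose $a_1,a_2$ with $a_1+a_2=1$ and $a_1^n+a_2^n=0$, and combine the two rescalings of $\tau$. We get an unobstructed solution with the same linear term. Since $\mathfrak m$ is nilpotent, the proposition follows by induction.
\end{proof}

\subsection{Ext algebras}

\begin{prop}\label{next degree}
Let $d\geq2$. Let $\fq'$ be a graded object of $\cZ$ which has the character prescribed for $\fq$ in degrees less than $d$, and is zero in the other degrees. Put $\cS'=\Sym(\fq')$. Suppose that an algebra map $\cS'\to\cR$ has its cone $Q$ in degrees $\geq d$. Then $H^d(Q)$ lies in $\cZ$ and has the character prescribed for $\fq^d$.
\end{prop}

\begin{proof}
Consider the functor $\Psi=\Phi(-)\star\St$ on $D^{\check H}_\perf(\cS')$. We write $V$ for the free module $V\otimes\cS'$. Let $Q(P,P')$ be the cone of $\RHom(P,P')\to\RHom(\Psi P,\Psi P')$. By Proposition \ref{steinberg}, $H^d(Q)\otimes\St\simeq\bE\otimes\St$ for some representation $\bE$ of $\check H$. The complex $Q(V,V')$ lies in degrees $\geq d$, and
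\[H^dQ(V,V')=\Hom(V,V'\otimes\bE).\]
The dimension of $\Hom(V_{\eta+\kappa},V_\eta\otimes\bE)$ tends to that of the weight space $\bE_\kappa$ as $\eta\to\infty$. We compute it for $\kappa$ fixed and $\eta$ sufficiently dominant.

\emph{A model for the costandard sheaf.} Let $\check B\subset\check H$ be the negative Borel subgroup. The weights of $\fq'$ are multiples of roots, so the span $\fq^-$ of the negative weight spaces is $\check B$-stable. Put
\[\widetilde\nabla=R\Ind_{\check B}^{\check H}\big(\eta\otimes\cS'/(\fq^-)\big).\]
By the Koszul resolution and the Borel--Weil--Bott theorem, $\widetilde\nabla$ is the dg module
\begin{equation}\label{koszul}
\bigoplus_{k\geq0}\Ind_{\check B}^{\check H}(\eta\otimes\wedge^k\fq^-)[k]\otimes\cS'
\end{equation}
with the Koszul differential. The term $k=0$ is $V_\eta$. The other terms have generators in degrees $\geq1$, and their constituents $V_\mu$ have $\mu<\eta$. The differential has coefficients of degree $\geq2$. So the perverse cohomology of $\Psi\widetilde\nabla$ is $\Ind_{\check B}^{\check H}(\eta\otimes\wedge^\bullet(\fq^-[1]))\otimes\St$.

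The weights of $\cS'/(\fq^-)$ are $\geq0$. Also, $\Ext^*_{\check B}(\nu,\nu')=0$ for characters $\nu,\nu'$, unless $\nu\geq\nu'$. So Frobenius reciprocity gives
\begin{equation}\label{orthogonal}
\RHom(V_\mu,\widetilde\nabla)=0\quad\text{if }\mu\not\geq\eta,\qquad\RHom(V_\eta,\widetilde\nabla)=\Sym(\fq'_0),
\end{equation}
where $\fq'_0$ is the zero weight space. The complex $\RHom(V_\mu,\widetilde\nabla)$ also vanishes if $\mu-\eta$ is a non-zero element of $\widehat M$.

Put $\nabla=\nabla^{\varsigma+\eta}$. It is indecomposable, so it lies in the Steinberg block. The same formulas hold for $\RHom(\St_\mu,\nabla)$, with $H^*(BM^0)$ in place of $\Sym(\fq_0')$. Restriction to the open orbit gives a map $\Psi\widetilde\nabla\to\nabla$, whose cone $C$ is supported on smaller orbits. For $\mu\not\geq\eta$, we deduce from \eqref{orthogonal} that $\RHom(\St_\mu,C)=Q(V_\mu,\widetilde\nabla)[1]$. Hence $C\in{}^p\cD^{\geq d-1}$, and
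\begin{equation}\label{cone}
\Hom(\St_\mu,\pH^{d-1}C)=\Hom(V_\mu,V_\eta\otimes\bE)\qquad(\mu\not\geq\eta).
\end{equation}

\emph{Weights not comparable with zero.} For such $\kappa$ and $\mu=\eta+\kappa$, the left side of \eqref{cone} vanishes by the support of $C$. So $\bE_\kappa=0$.

\emph{Weights with zero $\Lambda$-component.} For such $\kappa$ and $\mu=\eta+\kappa$, the complex $\RHom(\St_\mu,C)$ lies in degrees $>d$. This follows from the support of $C$ and the semisimplicity of the block. So $\bE_\kappa=0$ if $\kappa\neq0$. For $\kappa=0$ we find that the cone of the map
\[\Sym(\fq_0')\to H^*(BM^0)\]
lies in degrees $\geq d$, and that its $H^d$ is $\bE_0$.

In any fixed range of degrees, this map is multiplicative for $\eta\gg0$. Indeed, the algebra $(\on{End}V_\eta\otimes\cS')^{\check H}$ surjects onto the source in that range. Its maps to the source and the target are algebra maps: the first is the action on the highest weight line over the dual of $\fq'_0$, and the second is restriction to the open orbit. Both rings are polynomial, so $\fq'_0$ maps onto the indecomposables of degree less than $d$. Therefore $\bE_0$ is the space of indecomposables of degree $d$.

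\emph{Weights in $-\bN b_i$.} We first show that the boundary map $\pH^{d-1}C\to\pH^d\Psi\widetilde\nabla$ is zero. Let $P$ be the quotient of \eqref{koszul} by the term $k=0$. A simple summand $\St_\mu$ of $\pH^{d-1}C$ gives a map $\St_\mu\to\Psi P[d]$. Since $Q(V_\mu,P)$ lies in degrees $>d$, this map comes from a cycle of degree $d$ in $P$. The boundary map is given by the components of that cycle with constant coefficients. The component with $k=1$ is zero, because $\fq^-[1]$ lies in degrees $\leq d-2$. Those with $k\geq2$ are zero, because the Koszul differential is injective on them and is homogeneous for the polynomial degree.

So the character of $\pH^{d-1}C$ is that of $\pH^{d-1}\nabla$ minus that of $\pH^{d-1}\Psi\widetilde\nabla$. Restrict to the direction $-b_i$ from $\varsigma+\eta$, up to a fixed depth, and invert the variables in \eqref{GK}. By duality, $\nabla$ has graded character \eqref{GK}. Each $\St_\mu$ that occurs has character $e^{\varsigma+\mu}u_i$, by Proposition \ref{rank one}. So $\Psi\widetilde\nabla$ has graded character \eqref{GK} with only the factors of degree less than $d$. In degree $d-1$, the difference is $u_ix$ times the multiplicity prescribed for $b_i$ in $\fq^d$. By \eqref{cone}, $\bE$ has the prescribed weights in the direction $-b_i$.

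The weights of $\bE$ are $\mathrm W$-stable, and they are all comparable with zero. By the remark before Proposition \ref{steinberg}, each non-zero one is conjugate into some $-\bN b_i$. So $\bE$ has the prescribed character, and so does $H^d(Q)$. All the weights of $H^d(Q)$ then have parity $d$, so the odd generators act on it by zero.
\end{proof}

\subsection{Change of group}\label{ss:change}
Let $G$ be arbitrary. If $\varrho$ does not exist, use the perversity $\lfloor\pr\rho\eta\rfloor$. Let $G^{\mathrm{sc}}$ be the simply connected cover of the derived group, $Z$ the anisotropic part of the connected center, and $A_{\mathrm{ad}}$ the maximal split torus of the adjoint group. Put
\[G_1=(G^{\mathrm{sc}}\rtimes A)\times Z,\qquad G_2=G_1\rtimes A_{\mathrm{ad}}.\]
The group $G_2$ is ample. We show that Theorems \ref{intro abelian} and \ref{intro main} for $G_2$ imply them for $G$.

The space $\Gr_{G_1}$ is a union of components of $\Gr_{G_2}$. For sheaves on it, let $r$ be the restriction of equivariance from $G_2$ to $G_1$. The quotient $G_2(\bR)/G_1(\bR)$ is homotopy equivalent to $A_{\mathrm{ad}}[2]$. So every object for $G_1$ is a summand of some $rX$, and
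\begin{equation}\label{restriction}
\RHom(rX,rY)=\bigoplus_\chi\RHom(X,\chi\star Y),
\end{equation}
where $\chi$ runs over the characters of $A_{\mathrm{ad}}[2]$. On the spectral side $r$ coarsens the grading, and the same two statements hold. The generators of $\U$ act in the same way on $Y$ and on $\chi\star Y$. So Theorem \ref{abelian} descends to $G_1$. The algebra map $\Sym(\fq)\to\cR$ restricts to $G_1$, and by \eqref{restriction} the resulting functor $\Phi$ is again an equivalence.

The map $G_1(\bR)\to G(\bR)$ is surjective. Its kernel is central and homotopy equivalent to a finite group. Each component of $\Gr_G$ is the homeomorphic image of a component of $\Gr_{G_1}$. On that component, $\cD_G$ is the summand of $\cD_{G_1}$ on which the kernel acts trivially. This is the condition that the weights have their second components in $\widehat M$. The spectral categories for $G$ are the corresponding sums of summands. So both equivalences descend to $G$.

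If $\varrho$ exists for $G$, pull it back to $G_1$ and extend it to $G_2$. Restriction to $G_1$ and direct image to $G$ are then monoidal, and they commute with $\bF$. So the equivalence $\cC\simeq\Rep(\U)$ is monoidal, and $\Phi$ is $\cC$-linear.

\subsection{Derived geometric Satake equivalence}
We use the following result of Chen and Yi, transported to the real affine Grassmannian by the equivalence of Chen and Nadler. We need it only for quasi-split groups.

\begin{thm}[{\cite[Theorem 82 and \S1.2.4]{CY}, \cite[Theorem 1.1]{CN}}]\label{CY}
Let $G$ be simply connected, and let $X\in\cC$ be simple with support $\overline{\Gr^\lambda}$. Then $\Hom_\cD(X,\one[j])=0$ unless $j\equiv\pr\rho\lambda$ modulo $2$.
\end{thm}

\begin{thm}\label{main}
For every $G$ there is a graded representation $\fq$ of $\check H$ with the prescribed character, and there is an equivalence
\[\Phi:D^\U_\perf(\Sym(\fq))\simeq\cD\]
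which sends $\bF(X)\otimes\Sym(\fq)$ to $X$ for $X\in\cC$.
\end{thm}

\begin{proof}
By Section \ref{ss:change} we may assume that $G$ is ample. We construct, by induction on $d\geq2$, algebra maps $\cS'\to\cR$ as in Proposition \ref{next degree}. For $d=2$ we take $\cS'=\one$.

Given $\cS'\to\cR$, put $\fq^d=H^d(Q)$. Suppose that the map $\fq^d\to Q[d]$ lifts to $\cR[d]$. Then $\cS'\to\cR$ is injective on $H^{d+1}$. Proposition \ref{formality} gives a map $\Sym(\fq'\oplus\fq^d)\to\cR$ with the chosen values on generators. It is bijective on cohomology in degrees $\leq d$. It is injective in degree $d+1$, where the two symmetric algebras agree. So the induction continues. For large $d$ there are no more generators, so the cone has no cohomology, and $\Sym(\fq)\simeq\cR$.

It remains to construct the lifts. The obstruction lies in
\begin{equation}\label{obstruction}
\bigoplus_j\Ext_\U^{d+1-j}(\fq^d,\cS'^j).
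\end{equation}

\emph{Quasi-split groups.} Here $\fq$ lies in degree $2$, so we only need to treat $d=2$ and $\cS'=\one$. An irreducible summand of $\fq^2$ without a zero weight has weights $(2\alpha)^\vee$ for a multipliable root $\alpha$. These lie outside the span of the $\alpha_i^\vee$, so the summand has no extensions with $\one$. It is therefore enough to lift a subobject of $\fq^2$ which contains the zero weight space.

Let $\mathrm R$ be Nadler's nearby cycles functor from the Satake category of $G_\bC$ to $\cD$. Let $Y=\mathrm R(\mathrm{IC}_V)$, with $V$ irreducible. As $G$ is quasi-split, $Y$ is perverse up to a shift, and $Y\star Y^\vee$ is semisimple \cite[Theorems 1.2.2 and 1.2.3]{Na}. Take the equivariant Chern class of the determinant line bundle of a faithful representation. It gives a map $Y\to Y[2]$, hence a map $Y\star Y^\vee\to\one[2]$.

By Lemma \ref{braden}, $\mathrm R$ commutes with constant terms. So on the part of $\CT_{L_\emptyset}(Y)$ coming from a weight $\lambda$ of $V$, the class acts through the character of $M$ on the determinant line at $t^\lambda$. These characters span $H^2(BM)$ as $\lambda$ varies. We obtain a semisimple object $X$ and a map $a:X\to\one[2]$ whose constant term $\bF_0(X)\to H^2(BM)$ is surjective.

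Let $X'$ be the kernel of the induced map $X\to\fq^2$. The restriction of $a$ to $X'$ comes from $\Ext^2_\cC$. Its constant term is zero, because $\cC_{L_\emptyset}$ is semisimple. So $\dim\bF_0(X/X')\geq\dim H^2(BM)$, and $X/X'$ contains the zero weight space of $\fq^2$. Restricting $a$ to a complement of $X'$ gives the lift. This proves the theorem for all quasi-split groups.

\emph{General groups.} We claim that $\Ext^j_\U(V,\one)=0$ if $V\in\cZ$ has parity different from $j$. The claim implies that \eqref{obstruction} vanishes, since $\fq^d$ has parity $d$ and $\cS'^j$ has parity $j$.

We may assume that the weights of $V$ lie in the span of the $\alpha_i^\vee$. Coarsening the grading is injective on $\Ext$, as in \eqref{restriction}, so we may replace $G$ by $G^{\mathrm{sc}}$.

There is a simply connected quasi-split group $G^*$ which has the same restricted root system as $G$, and whose simple roots have multiplicities of the same parities. We find it one irreducible factor at a time. By \eqref{even}, a non-reduced factor has all its $m_i$ even, and we take $\on{SU}(p+1,p)$. If a reduced factor has all its multiplicities even, we take a complex group. If it has them all odd, we take a split group. Otherwise, \eqref{even} shows that the factor has type $B$, $C$ or $F_4$, with odd multiplicity on the long roots. We then take $\on{Spin}(p,p+2)$, $\on{SU}(p,p)$ or $E_{6(2)}$.

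The algebra $\U^*$ of $G^*$ has additional generators $E_i',F_i'$, for the indices $i$ with $m_i$ odd and at least $3$. By Section \ref{ss:roots}(c), $\Gamma$ is the subgroup of $\Gamma^*$ on which $t_i=1$ for these indices. Letting the new generators act by zero gives an exact functor $\Rep(\U)\to\Rep(\U^*)$. It has an exact left inverse: keep the weights in $\Gamma$, and forget the new generators. So $\Ext^j_\U(V,\one)$ embeds in $\Ext^j_{\U^*}(V,\one)$.

By the quasi-split case, the last group is a direct summand of $\Hom(V,\one[j])$ computed in the real Satake category of $G^*$. The parity of $V$ is the same for both groups, because $\pr\rho{\alpha_i^\vee}\equiv m_i$ modulo $2$. So the claim follows from Theorem \ref{CY}.
\end{proof}

\end{document}
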